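\documentclass[12pt,a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{asm}{Assumption}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}

\title{Stochastic regularization effects of a planar Brownian motion on nonlinear transport equations}
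\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\allowdisplaybreaks
\maketitle

\begin{abstract}
\noindent
Flandoli, Gubinelli and Priola asked whether regularization by noise extends to random drifts and to the nonlinear transport equations of fluid dynamics. We show that in the plane two real Brownian motions are enough. They drive two explicit, time-independent shear flows, which can be taken arbitrarily close to constants in a H\"older norm. This noise regularizes every adapted random function. For every $p>1$, a noise of this kind, of any positive intensity, gives strong existence and pathwise uniqueness for the Euler equations with vorticity in $L^1\cap L^p$. We also treat the SQG and porous media equations, and conservation laws without entropy conditions.
\end{abstract}

\section{Introduction}

Flandoli, Gubinelli and Priola proved in \cite{FGP10} that a linear transport equation with a H\"older drift becomes well posed when its solution is translated by a Brownian motion $W$. Their proof rests on the \textit{It\^o-Tanaka trick}. In its simplest form, if $f$ is deterministic and $F$ solves $\partial_tF+\frac12\Delta F=f$ with $F(T,\cdot)=0$, then
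\begin{equation}\label{eq:trick}
\int_0^T f(t,x+W_t)\,dt=-F(0,x)-\int_0^T\nabla F(t,x+W_t)\cdot dW_t,
\end{equation}
and the right-hand side is smoother in $x$ than $f$. They asked whether this mechanism can reach the equations of fluid dynamics. There the drift is a function of the unknown, so it depends on $W$.

\medskip\noindent
Two obstructions are well known. For the random function $f(t,x)=f_0(x-W_t)$, the integral in \eqref{eq:trick} equals $Tf_0(x)$, and nothing is gained. For a translation invariant nonlinear equation, the change of variables $x\mapsto x+W_t$ removes the noise. Duboscq and R\'eveillac \cite{DR} extended \eqref{eq:trick} to random functions under conditions on their Malliavin derivatives (see also \cite{CDR,Zhao}). By the second obstruction, no such extension can restore uniqueness for the unforced Euler equations.

\medskip\noindent
In this paper we keep the Brownian motion $W=(W^1,W^2)$ of \cite{FGP10}, in dimension two, and show that an arbitrarily small change of its coefficient removes both obstructions. We consider
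\begin{equation}\label{eq:intro}
d\theta+\sigma(x_2)\,\partial_1\theta\circ dW^1_t+\sigma(x_1)\,\partial_2\theta\circ dW^2_t=f\,dt,\qquad x\in\R^2,
\end{equation}
where, for some $\alpha\in(0,1)$ and any sufficiently small $\eps_0>0$,
\begin{equation}\label{eq:example}
\sigma(z)=1+\eps_0\sum_{n\ge1}n^{-1/4}e^{-\alpha\sqrt n}\cos\big(\lfloor e^{\sqrt n}\rfloor z\big).
\end{equation}
This function is H\"older continuous of every order below $\alpha$. For $\eps_0=0$ and $\theta_0=0$, the quantity $\theta_T(x+W_T)$ is the time-average in \eqref{eq:trick}. For $\eps_0>0$ we prove in Theorem \ref{thm:main} that
\begin{equation}\label{eq:introest}
\E\int_0^T\|\theta_t\|_{L^2}^2\,dt\le C\Big(\|\theta_0\|_{H^{\alpha-1}}^2+\E\int_0^T\|f_t\|_{H^{2\alpha-2}}^2\,dt\Big)
\end{equation}
for \textit{every} adapted $f$. Thus $2-2\alpha$ derivatives are gained, however $f$ depends on the past of $W$. In particular $f$ may depend on $\theta$. This has the following consequences.
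\begin{itemize}
\item The Euler equations
\[
d\omega+u\cdot\nabla\omega\,dt+\sigma(x_2)\,\partial_1\omega\circ dW^1_t+\sigma(x_1)\,\partial_2\omega\circ dW^2_t=f\,dt,\qquad u=\nabla^\perp\Delta^{-1}\omega,
\]
have a pathwise unique strong solution for all $\omega_0\in L^1\cap L^p$ and $f\in L^1(0,T;L^1\cap L^p)$, as soon as $\alpha<1-1/p$. The same holds for the surface quasi-geostrophic (SQG) and incompressible porous media equations if $\alpha<1/2-1/p$ (Theorem \ref{thm:euler}).
\item The continuity equation is well posed for every adapted drift in the class $L^q_tL^p_x$, $2/p+2/q<1$, of \cite{KR,DR}, provided that $\alpha$ is small. No Malliavin differentiability is required. For $\alpha<1/2$, weak solutions of scalar conservation laws with Lipschitz flux are unique without any entropy condition (Theorem \ref{thm:flux}).
\item The autonomous, uniformly elliptic SDE $dX^1=\sigma(X^2)dW^1$, $dX^2=\sigma(X^1)dW^2$ fails to be pathwise unique, however close $\alpha$ is to $1$ (Corollary \ref{cor:sde}).
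\end{itemize}
These statements remain true when $\sigma$ is multiplied by any positive constant.

\medskip\noindent
Without noise, uniqueness for the Euler equations in this class fails for $2<p<\infty$, by the work of Vishik \cite{Vishik,ABC}; the recent preprint \cite{HQSZ} treats the unforced case. It also fails for bounded solutions of the porous media equation \cite{CFG}. Smooth transport noise prevents the collapse of point vortices \cite{FGP11} and preserves Yudovich's theorem \cite{BFM}, but it does not stop convex integration \cite{HLP}. The closest earlier work is that of Coghi and Maurelli \cite{CM}, who obtained uniqueness for unbounded vorticity with the rough Kraichnan noise. Their theorem has been extended to larger ranges of exponents and to other active scalars \cite{JL,BGM,BG}; see also \cite{GLP,LT} and, for the linear equation, \cite{GGM,Rowan}. Our exponents are the ones familiar from these papers, and we take from \cite{CM,GGM} the idea of following a negative Sobolev norm. What is new is the noise. Those works use infinitely many Brownian motions and a translation invariant covariance, for which the energy spectrum solves a closed equation. Finitely many Brownian motions cannot produce such a noise, since a continuous, translation invariant covariance of finite rank is smooth. To our knowledge, no finite-dimensional noise was known to restore uniqueness for the Euler equations with unbounded vorticity.

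\medskip\noindent
Our proof applies the It\^o-Tanaka trick to a \textit{pair} of particles. If they are at distance $r$, their separation changes on the time scale $r^{2-2\alpha}$. The pair is swept across a distance $r$ in the much shorter time $r^2$, so the separation feels only the spatial average of the squared increments of $\sigma$. We make this precise by solving a Poisson equation in the position of the pair at each scale, in the manner of the perturbed test functions of \cite{PSV}. A related central limit effect underlies the examples of Hess-Childs and Rowan \cite{HR}. The averaged operator is that of a shear version of the Kraichnan model (compare \cite{Rowan}). It is anisotropic and degenerate, and the second ingredient is an explicit Lyapunov function for it, valid for all $\alpha\in(0,1)$.

\medskip\noindent
The plan is the following. Section \ref{sec:not} contains the notations, the assumption on $\sigma$ and a calculus for two-point kernels. In Section \ref{sec:two} we define solutions and study the averaged and the non-averaged two-point operators. The main estimate and its applications are proved in Section \ref{sec:main}.

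\section{Notations and preliminaries}\label{sec:not}

\subsection{Main notations}

We fix $T>0$ and a filtered probability space satisfying the usual conditions, which carries a planar Brownian motion $W$. By \textit{adapted} we mean progressively measurable. Solutions are real-valued and initial data are deterministic. Constants $C$ may change from line to line.

We write $\|\cdot\|_a$ for the norm of the Sobolev space $H^a=H^a(\R^2)$, so that $\|\cdot\|_0$ is the $L^2$ norm. Other Lebesgue norms are written in full. The duality bracket is $\langle\cdot,\cdot\rangle$, and $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$. The Fourier multiplier with symbol $g$ is $g(D)$; it is the convolution with the function $K$ such that $\hat K=g$. The letters $\lambda,\Lambda$ range over $\{1,2,4,\dots\}$. We fix a smooth radial function $\varphi$, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$, and set
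\[
P_{\le\lambda}=\varphi(D/\lambda),\qquad P_1=P_{\le1},\qquad P_\lambda=P_{\le\lambda}-P_{\le\lambda/2}\quad(\lambda\ge2).
\]

We shall use three standard facts. First, multiplication by a bounded $\eta$-H\"older function is bounded on $H^a$ for $|a|<\eta<1$. Second, by the Sobolev and H\"older inequalities,
\begin{equation}\label{eq:prod}
\|uv\|_{-a_1}\le C\|u\|_{a_2}\|v\|_{L^p}\qquad\text{if } a_1,a_2\in[0,1),\quad a_1+a_2=2/p .
\end{equation}
Third, for $\tau>\rho$, $s\in\R$ and $\eps>0$,
\begin{equation}\label{eq:interp}
\|\theta\|_{-\tau}^2\le\eps\|\theta\|_{-\rho}^2+C_\eps\|\theta\|_{-s}^2 .
\end{equation}

\subsection{The noise coefficient}

The following assumption is in force throughout the paper.

\begin{asm}\label{asm}
Let $\alpha\in(0,1)$. The function $\sigma(z)=\sum_{m\in\mathbb Z}\sigma_me^{imz}$ is strictly positive, and:
\begin{itemize}
\item[(i)] $\sum_m|m|^a|\sigma_m|<\infty$ for every $a\in(0,\alpha)$;
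\item[(ii)] $M^{2\alpha}\sum_{m>M}|\sigma_m|^2$ converges to some $c_0\in(0,\infty)$ as $M\to\infty$;
\item[(iii)] for every $\eps\in(0,1)$ there is $c_\eps>0$ such that $|m-n|\ge c_\eps|m|^{1-\eps}$ whenever $m\ne n$ and $\sigma_m\sigma_n\ne0$.
\end{itemize}
\end{asm}

The function \eqref{eq:example} satisfies this assumption for small $\eps_0>0$, and so do its positive multiples. Indeed, the integers $m_n=\lfloor e^{\sqrt n}\rfloor$ increase strictly, with gaps comparable to $m_n/\log m_n$, and $\sum_{n>N}n^{-1/2}e^{-2\alpha\sqrt n}\sim\alpha^{-1}e^{-2\alpha\sqrt N}$.

By (i), $\sigma$ is H\"older continuous of every order below $\alpha$. By Wiener's lemma for the algebra of Fourier series that are absolutely summable against the weight $(1+|m|)^a$, the functions $\sigma^2$ and $\sigma^{-2}$ also satisfy (i). From (ii) we get
\begin{equation}\label{eq:tails}
\sum_{|m|>M}|\sigma_m|^2\le CM^{-2\alpha},\qquad \sum_{|m|\le M}m^2|\sigma_m|^2\le CM^{2-2\alpha},\qquad M>0 .
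\end{equation}
From now on $\rho\in[0,\alpha)$ is a parameter, and
\begin{equation}\label{eq:param}
s:=\rho+1-\alpha\in(0,1),\qquad \tau_0:=\frac{\rho+\alpha}2 .
\end{equation}
The value $\rho=0$ suffices everywhere, except in Section \ref{sec:euler} when $\alpha\ge1/2$.

\subsection{A calculus for two-point kernels}

We identify a kernel $A(x,y)$ on $\R^2\times\R^2$ with the operator $\theta\mapsto\int A(\cdot,y)\theta(y)dy$. For numbers depending on $\lambda$, we write $X_\lambda\preceq\lambda^a$ if $X_\lambda\le C_\eps\lambda^{a+\eps}$ for every $\eps>0$. Let $\varpi_\lambda(k)=(1+|k|/\lambda)^{\tau_0}$.

\begin{defi}
We write $A_\lambda=\cO(\lambda^a)$ if
\[
A_\lambda(x,y)=\sum_{k,l\in\mathbb Z^2}e^{i(k\cdot x+l\cdot y)}K_{\lambda,k,l}(x-y),
\]
where the functions $\hat K_{\lambda,k,l}(\lambda\,\cdot)$ are smooth, are supported in a fixed ball, and satisfy for every $N$
\[
\sum_{k,l}\varpi_\lambda(k)\varpi_\lambda(l)\,\big\|\hat K_{\lambda,k,l}(\lambda\,\cdot)\big\|_{C^N}\preceq\lambda^a .
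\]
\end{defi}

For $\phi(x,y)=\sum\phi_{k,l}e^{i(k\cdot x+l\cdot y)}$ we set $|\phi|_\lambda=\sum\varpi_\lambda(k)\varpi_\lambda(l)|\phi_{k,l}|$. For a real function $\phi(z)=\sum\phi_me^{imz}$ of one variable, and $j=1,2$, we set
\begin{gather*}
[\phi]_j(x,y)=\phi(x_j)-\phi(y_j),\qquad S_\phi(z)=\sum_m|\phi_m|^2|e^{imz}-1|^2,\\
|\phi|'_\lambda=\sum_m|\phi_m|\min\Big\{\frac{|m|}\lambda,\Big(\frac{|m|}\lambda\Big)^{\tau_0}\Big\}.
\end{gather*}
In the next lemma $\phi$ may depend on $\lambda$.

\begin{lemma}\label{lem:calc}
Let $A_\lambda=\cO(\lambda^a)$.
\begin{itemize}
\item[(i)] For $0\le\tau\le\tau_0$ we have $\|A_\lambda\|_{H^{-\tau}\to H^\tau}\preceq\lambda^{a+2\tau}$.
\item[(ii)] If $|\phi|_\lambda\preceq\lambda^{a'}$, then $\phi A_\lambda=\cO(\lambda^{a+a'})$.
\item[(iii)] If $|\phi|'_\lambda\preceq\lambda^{a'}$, then $[\phi]_jA_\lambda=\cO(\lambda^{a+a'})$ and $S_\phi(x_j-y_j)A_\lambda=\cO(\lambda^{a+2a'})$.
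\end{itemize}
All products are pointwise products of kernels.
\end{lemma}

\begin{proof}
The term of index $(k,l)$ has norm at most $\|\hat K_{\lambda,k,l}\|_{L^\infty}$ on $L^2$. It involves only frequencies below $C\lambda+|l|$ of its argument, and produces only frequencies below $C\lambda+|k|$. This gives (i). Item (ii) follows from $\varpi_\lambda(k+k')\le\varpi_\lambda(k)\varpi_\lambda(k')$.

For (iii), we multiply by one factor $e^{imx_j}-e^{imy_j}$. If $|m|>\lambda$, we treat its two terms separately, at a cost $2\varpi_\lambda(m)\le4(|m|/\lambda)^{\tau_0}$. If $|m|\le\lambda$, we write it as $e^{imy_j}(e^{im(x_j-y_j)}-1)$. This replaces a symbol $\hat K$ by $\hat K(\cdot-me_j)-\hat K$. After rescaling, the radius of the support grows by at most $1$, and the new $C^N$ norm is at most $|m|/\lambda$ times the old $C^{N+1}$ norm. Summing over $m$ gives the first claim. For the second, we use this bound twice on each term $|\phi_m|^2(e^{imx_j}-e^{imy_j})(e^{-imx_j}-e^{-imy_j})$.
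\end{proof}

\section{Transport SPDEs and their two-point operators}\label{sec:two}

\subsection{A transport SPDE with random source}

Set
\[
V_1=\sigma(x_2)\partial_1,\qquad V_2=\sigma(x_1)\partial_2,\qquad L=\tfrac12(V_1^2+V_2^2)=\tfrac12\sigma(x_2)^2\partial_1^2+\tfrac12\sigma(x_1)^2\partial_2^2 .
\]
Each coefficient commutes with the derivative next to it. Hence $V_k:L^2\to H^{-1}$ and $L:L^2\to H^{-2}$ are well defined, although $\sigma$ is not differentiable. The It\^o form of \eqref{eq:intro} is
\begin{equation}\label{eq:spde}
\theta_t=\theta_0+\int_0^t(L\theta_r+f_r)\,dr-\sum_{k=1}^2\int_0^tV_k\theta_r\,dW^k_r .
\end{equation}

\begin{defi}\label{def:sol}
Let $f$ be adapted, with $f\in L^1(0,T;H^{-3})$ a.s. A solution with source $f$ is an adapted process $\theta$ which, almost surely, belongs to $L^\infty(0,T;H^{\alpha-1})\cap L^2(0,T;L^2)$ and satisfies \eqref{eq:spde} in $H^{-3}$ for all $t\in[0,T]$.
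\end{defi}

The source is allowed to depend on $\theta$. A solution is continuous in $H^{-3}$, hence bounded and weakly continuous in $H^{\alpha-1}$.

\begin{lemma}\label{lem:exist}
Let $\theta_0\in L^2$ and $q\in[2,\infty)$. Let $f$ and $b$ be adapted, with $\dv b=0$, and suppose that $\int_0^T\|f_t\|_0dt$ and $\sup_t\|b_t\|_{L^q}$ are bounded by a constant. Then there is a solution with initial datum $\theta_0$ and source $f-\dv(b\theta)$ such that, for every $p\in[1,\infty)$,
\begin{equation}\label{eq:Lp}
\sup_{t\le T}\|\theta_t\|_{L^p}\le\|\theta_0\|_{L^p}+\int_0^T\|f_t\|_{L^p}\,dt,\qquad\PP\text{-a.s.}
\end{equation}
\end{lemma}

\begin{proof}
Let $\sigma^\eps$ and $b^\eps$ be mollifications in space. The equation
\begin{equation}\label{eq:flow}
dX_t=b^\eps_t(X_t)\,dt+\sigma^\eps(X^2_t)e_1\,dW^1_t+\sigma^\eps(X^1_t)e_2\,dW^2_t
\end{equation}
has the same It\^o and Stratonovich forms, and its vector fields are divergence free. So it generates a flow $X^\eps_t$ of area-preserving diffeomorphisms \cite[Chapter 4]{Kunita}. Define $\theta^\eps$ by $\theta^\eps_t\circ X^\eps_t=\theta_0+\int_0^tf_r\circ X^\eps_r\,dr$. Then \eqref{eq:Lp} holds for $\theta^\eps$. For $\phi\in C_c^\infty$, It\^o's formula applied to $\langle\theta^\eps_t,\phi\rangle=\langle\theta^\eps_t\circ X_t^\eps,\phi\circ X^\eps_t\rangle$ gives
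\[
d\langle\theta^\eps,\phi\rangle=\big(\langle f,\phi\rangle+\langle\theta^\eps,b^\eps\cdot\nabla\phi+L^\eps\phi\rangle\big)dt+\sum_k\langle\theta^\eps,V^\eps_k\phi\rangle\,dW^k,
\]
where $L^\eps,V_k^\eps$ are defined with $\sigma^\eps$. Along a subsequence, $\theta^\eps$ converges weakly in $L^2(\Omega\times[0,T]\times\R^2)$ to an adapted $\theta$. The functions $b^\eps\cdot\nabla\phi$, $L^\eps\phi$ and $V_k^\eps\phi$ converge strongly in this space, so the identity passes to the limit. So does \eqref{eq:Lp}, which defines a closed convex set. It remains to take the version of $\theta$ given by the right-hand side of the equation.
\end{proof}

Quadratic functionals of a solution evolve according to the two-point operator
\[
\cL=\tfrac12\big(\sigma(x_2)\partial_{x_1}+\sigma(y_2)\partial_{y_1}\big)^2+\tfrac12\big(\sigma(x_1)\partial_{x_2}+\sigma(y_1)\partial_{y_2}\big)^2 .
\]
Let $\partial_i^+=\partial_{x_i}+\partial_{y_i}$. Here and below, $\sum_{i\ne j}$ is the sum over $(i,j)=(1,2),(2,1)$. Then
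\begin{equation}\label{eq:L}
2\cL=\sum_{i\ne j}\Big(\sigma(x_j)^2(\partial_i^+)^2-2\sigma(x_j)[\sigma]_j\,\partial_i^+\partial_{y_i}+[\sigma]_j^2\,\partial_{y_i}^2\Big).
\end{equation}
On a kernel $K(x-y)$ only the last term survives. The average of $[\sigma]_j^2$ over translations of the pair $(x,y)$ is $S_\sigma(x_j-y_j)$. We first study the operator obtained from this averaging.

\subsection{The averaged two-point operator}

If $\hat K=g$, the function $\frac12\sum_{i\ne j}S_\sigma(z_j)\partial_i^2K(z)$ has Fourier transform
\begin{equation}\label{eq:A}
\cA g(\xi)=\sum_{m\ge1}|\sigma_m|^2\,\Delta_g(\xi,m),\qquad
\Delta_g(\xi,h):=\sum_{i\ne j}\xi_i^2\big(g(\xi+he_j)+g(\xi-he_j)-2g(\xi)\big).
\end{equation}
We look for a positive symbol $g$ of order $-2s$ such that $\cA g$ is negative at infinity. By Assumption \ref{asm}(ii), $\cA$ behaves there like a multiple of
\[
\cA_0g(\xi)=\int_0^\infty\Delta_g(\xi,h)\frac{dh}{h^{1+2\alpha}}=-c_\alpha\big(\xi_1^2|\partial_2|^{2\alpha}g+\xi_2^2|\partial_1|^{2\alpha}g\big)(\xi),
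\]
where $|\partial|^{2\alpha}$ is the fractional Laplacian in one variable and $c_\alpha>0$. After division by $\xi_1^2\xi_2^2$ the variables separate. The self-similar profile of the resulting one-dimensional problem solves \eqref{eq:Phi} below. This is also the stationary equation of a stable process in a quartic potential, studied in \cite{Chechkin}. We prove the facts that we need.

\begin{lemma}\label{lem:Phi}
There is a smooth even function $\Phi$ on $\R$, positive almost everywhere, such that
\begin{equation}\label{eq:Phi}
|\partial|^{2\alpha}\Phi=(x^3\Phi)',
\end{equation}
and $|\Phi^{(k)}(x)|\le C_{k,\beta'}\langle x\rangle^{-1-\beta'}$ for all $k\ge0$ and $\beta'\in(2,2+2\alpha)$.
\end{lemma}

\begin{proof}
\textbf{Step 1:} Construction. Let $\beta=2+2\alpha$ and, for $z\neq0$,
\[
\psi(z)=\frac1{2\pi i}\int_{\operatorname{Re}\nu=1}M(\nu)|z|^{-\nu}d\nu,\qquad
M(\nu)=\beta^{3\nu/\beta}\,\frac{\Gamma(\nu/\beta)\,\Gamma((\nu+2)/\beta)}{\Gamma(1-(\nu+1)/\beta)} .
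\]
The function $\psi$ is real and even. By Stirling's formula, $M$ decays exponentially as $|\operatorname{Im}\nu|\to\infty$, uniformly on vertical strips. Its only poles in $\operatorname{Re}\nu>-\beta$ are simple poles at $0$ and $-2$. Moving the contour to the right shows that $\psi$ and its derivatives decay faster than any power at infinity. Moving it to $\operatorname{Re}\nu=-\beta'$ gives
\[
\psi(z)=\psi_0+\psi_2z^2+\tilde\psi(z),\qquad\psi_0\ne0,\qquad|\tilde\psi^{(k)}(z)|\le C_k|z|^{\beta'-k}\quad(k\ge0).
\]
In particular $\psi\in W^{3,1}(\R)$. Since $M(\nu+\beta)=-\nu(\nu+1)(\nu+2)M(\nu)$, we have $z\psi'''=|z|^{2\alpha}\psi$. So $\Phi(x)=\int e^{ixz}\psi(z)dz$ is a nonzero, smooth, real and even solution of \eqref{eq:Phi}.

Up to a Schwartz function, $z^k\psi$ is a sum over $n\ge0$ of smooth pieces of $z^k\tilde\psi$ supported where $|z|\sim2^{-n}$. The Fourier transform of the $n$-th piece is at most $C2^{-n(1+\beta')}\langle2^{-n}x\rangle^{-6}$. Summing gives the decay of $\Phi^{(k)}$.

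\smallskip\noindent
\textbf{Step 2:} Sign. Let $H_\eps(v)=v(v^2+\eps^2)^{-1/2}$. For some $c>0$,
\[
c\iint\frac{\big(H_\eps(\Phi(x))-H_\eps(\Phi(y))\big)\big(\Phi(x)-\Phi(y)\big)}{|x-y|^{1+2\alpha}}\,dx\,dy=\int H_\eps(\Phi)\,|\partial|^{2\alpha}\Phi\,dx .
\]
As $\Phi\in W^{2,1}$, the function $|\partial|^{2\alpha}\Phi$ is integrable. By \eqref{eq:Phi}, the right-hand side tends to $\int(x^3|\Phi|)'dx=0$ as $\eps\to0$. The integrand on the left is nonnegative, so Fatou's lemma gives $\sgn\Phi(x)=\sgn\Phi(y)$ for almost all $(x,y)$. We replace $\Phi$ by $-\Phi$ if necessary.
\end{proof}

If $\gamma$ is continuous on $\R^2\setminus\{0\}$ and homogeneous of degree $-2s$, then $\xi_i^2|\gamma(\xi)|\le C|\xi_i|^{2-2s}$. Since $s<1$, the function $\xi_i^2\gamma$ extends continuously by $0$ at the origin. With this convention $\Delta_\gamma$ is continuous on $\mathbb S^1\times(0,\infty)$.

\begin{lemma}\label{lem:gamma}
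There is a smooth, even, positive function $\gamma$ on $\R^2\setminus\{0\}$, homogeneous of degree $-2s$, such that $\sup_{\mathbb S^1}\cA_0\gamma<0$.
\end{lemma}

\begin{proof}
Let $N=1$ if $\alpha<1/2$ and $N=2$ otherwise. Then $N>2\alpha$, and we can choose $\beta'\in(2,2+2\alpha)$ with $N+2s<1+\beta'$. For $\gamma$ homogeneous of degree $-2s$ and $|\xi|=1$,
\begin{equation}\label{eq:Dgamma}
|\Delta_\gamma(\xi,h)|\le C\|\gamma\|_{C^N(\mathbb S^1)}\min(h^N,1).
\end{equation}
So $\gamma\mapsto\cA_0\gamma$ is bounded from $C^N(\mathbb S^1)$ to $C(\mathbb S^1)$. By mollification in the angle, it is enough to find $\gamma$ of class $C^N$. Set
\[
\gamma_0(\xi)=\int_0^\infty\Phi(r\xi_1)\Phi(r\xi_2)\,r^{2s-1}dr .
\]
This function is nonnegative, even and homogeneous of degree $-2s$. It is of class $C^N$ by the choice of $\beta'$. For $\xi_1\xi_2\ne0$, equation \eqref{eq:Phi} and an integration by parts give
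\begin{align*}
\cA_0\gamma_0(\xi)&=-c_\alpha\,\xi_1^2\xi_2^2\int_0^\infty r^{2s+2\alpha+1}(6+r\partial_r)\big[\Phi(r\xi_1)\Phi(r\xi_2)\big]dr\\
&=-c_\alpha(4-2s-2\alpha)\,\xi_1^2\xi_2^2\int_0^\infty r^{2s+2\alpha+1}\Phi(r\xi_1)\Phi(r\xi_2)\,dr<0 .
\end{align*}
Here Fubini's theorem applies because $2s+2\alpha<1+\beta'$, and the boundary term vanishes because $2s+2\alpha<2\beta'$. By continuity, $\cA_0\gamma_0\le0$ on the whole circle.

Now let $\gamma_1(\xi)=|\xi|^{-2s}$. At the four points $\pm e_1,\pm e_2$ we have $\Delta_{\gamma_1}=2(1+h^2)^{-s}-2<0$. So $\cA_0\gamma_1<0$ near these points, and $\gamma_0+\eps\gamma_1$ has the required properties for small $\eps>0$.
\end{proof}

We fix a smooth, even, positive function $g$ on $\R^2$ which equals $\gamma$ for $|\xi|\ge1$, and we set $g^\Lambda=g\,\varphi(\cdot/\Lambda)$.

\begin{prop}\label{prop:g}
The functions $\cA g^\Lambda$ are bounded uniformly in $\Lambda$ and converge pointwise to $\cA g$. Moreover, there is $c>0$ such that $\cA g(\xi)\le-c\langle\xi\rangle^{-2\rho}$ for all large $|\xi|$.
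\end{prop}

\begin{proof}
Uniformly in $\Lambda$, we have $|\nabla^kg^\Lambda(\xi)|\le C_k\langle\xi\rangle^{-2s-k}$. Taylor's formula for $h\le\langle\xi\rangle/2$, and the bound $\xi_i^2|g^\Lambda(\xi\pm he_j)|\le C\langle\xi_i\rangle^{2-2s}$ for larger $h$, give
\[
|\Delta_{g^\Lambda}(\xi,h)|\le C\langle\xi\rangle^{-2s}\min(h^2,\langle\xi\rangle^2).
\]
By \eqref{eq:tails}, $|\cA g^\Lambda(\xi)|\le C\langle\xi\rangle^{2-2\alpha-2s}=C\langle\xi\rangle^{-2\rho}$. Pointwise convergence follows by dominated convergence.

Let $|\zeta|=1$ and $R\ge2$. The functions $\xi_i^2(g-\gamma)$ are bounded and supported in the unit ball. So only the terms with $m\ge R/2$ contribute to $\cA(g-\gamma)(R\zeta)$, which is therefore at most $CR^{-2\alpha}=o(R^{-2\rho})$ in absolute value. By homogeneity,
\[
R^{2\rho}\cA\gamma(R\zeta)=\int_0^\infty\Delta_\gamma(\zeta,h)\,\mu_R(dh),\qquad\mu_R=R^{2\alpha}\sum_{m\ge1}|\sigma_m|^2\delta_{m/R}.
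\]
For every $h>0$, the mass $\mu_R((h,\infty))$ is at most $Ch^{-2\alpha}$ and tends to $c_0h^{-2\alpha}$. By \eqref{eq:Dgamma}, the contributions of small and large $h$ are therefore small, uniformly in $R$ and $\zeta$. On the remaining compact set $\Delta_\gamma$ is uniformly continuous. Hence the integral tends to $2\alpha c_0\,\cA_0\gamma(\zeta)$, uniformly in $\zeta$, and Lemma \ref{lem:gamma} concludes the proof.
\end{proof}

\subsection{The non-averaged two-point operator}

Let $K_\lambda(x-y)$ be the kernel of $g(D)P_\lambda$, and $g_\lambda=\hat K_\lambda$. Then $K_\lambda=\cO(\lambda^{-2s})$. The difference between $\cL K_\lambda$ and its average $(\cA g_\lambda)(D)$ is not of lower order. The next lemma, which is the main step of the paper, removes it by a correction of $K_\lambda$ which is of lower order.

\begin{lemma}\label{lem:corr}
There exist $\delta_1>0$ and real symmetric kernels $Z_\lambda$ such that
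\begin{equation}\label{eq:corr}
\cL(K_\lambda+Z_\lambda)=(\cA g_\lambda)(D)+\cO(\lambda^{-2\rho-\delta_1}),
\end{equation}
and, for $a,a'\ge0$ with $a+a'\le3$,
\begin{equation}\label{eq:Zbound}
\|Z_\lambda\|_{H^{-a}\to H^{a'}}\le C\lambda^{a+a'-2s-3\alpha/2}.
\end{equation}
Each $Z_\lambda$ is a finite sum of kernels $e^{i(k\cdot x+l\cdot y)}K(x-y)$ with $\hat K\in C_c^\infty$.
\end{lemma}

\begin{proof}
Set $\delta=\alpha/20$ and $\delta_1=\delta\min(1-\alpha,\alpha-\tau_0)$. Recall that $2-2s-2\alpha=-2\rho$. We use Lemma \ref{lem:calc} throughout.

\smallskip\noindent
\textbf{Step 1:} Reduction to the frequencies near $\lambda$. Let $\tilde\sigma$ be the part of the Fourier series of $\sigma$ with $\lambda^{1-\delta}\le|m|\le\lambda^{1+\delta}$. For $\tau_0<a<\alpha$, the minimum in the definition of $|\cdot|'_\lambda$ is at most $(|m|/\lambda)^a$. Outside the above range of $m$, it is at most $(|m|/\lambda)^a\lambda^{-\delta\min(1-a,a-\tau_0)}$. Taking $a$ close to $\alpha$ in Assumption \ref{asm}(i), we get
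\begin{equation}\label{eq:sigmanorms}
|\tilde\sigma|'_\lambda\le|\sigma|'_\lambda\preceq\lambda^{-\alpha},\qquad|\sigma-\tilde\sigma|'_\lambda\preceq\lambda^{-\alpha-\delta_1}.
\end{equation}
We have $[\sigma]_j^2-[\tilde\sigma]_j^2=[\sigma+\tilde\sigma]_j[\sigma-\tilde\sigma]_j$ and $S_\sigma-S_{\tilde\sigma}=S_{\sigma-\tilde\sigma}$. Since $\partial_i^2K_\lambda=\cO(\lambda^{2-2s})$, it follows from \eqref{eq:L} and \eqref{eq:A} that
\begin{equation}\label{eq:step1}
2\cL K_\lambda-2(\cA g_\lambda)(D)=\sum_{i\ne j}\big([\tilde\sigma]_j^2-S_{\tilde\sigma}(x_j-y_j)\big)\partial_i^2K_\lambda+\cO(\lambda^{-2\rho-\delta_1}).
\end{equation}

\smallskip\noindent
\textbf{Step 2:} The Poisson equation. Define the real trigonometric polynomials
\[
\chi_j(x,y)=-\sum_{m+n\ne0}\frac{\tilde\sigma_m\tilde\sigma_n}{(m+n)^2}\,(e^{imx_j}-e^{imy_j})(e^{inx_j}-e^{iny_j}).
\]
The operator $(\partial_j^+)^2$ multiplies the term of index $(m,n)$ by $-(m+n)^2$. The omitted terms of $[\tilde\sigma]_j^2$, those with $m+n=0$, add up to $S_{\tilde\sigma}(x_j-y_j)$. Therefore
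\begin{equation}\label{eq:poisson}
(\partial_j^+)^2\chi_j=[\tilde\sigma]_j^2-S_{\tilde\sigma}(x_j-y_j).
\end{equation}
By Assumption \ref{asm}(i), $\sum|\tilde\sigma_m|\preceq\lambda^{-\alpha(1-\delta)}$. By Assumption \ref{asm}(iii), $|m+n|^{-1}\preceq\lambda^{-(1-\delta)}$ for all nonzero terms of $\chi_j$. The frequencies of $\chi_j$ are at most $2\lambda^{1+\delta}$, so the two weights $\varpi_\lambda$ cost at most $C\lambda^{2\delta}$. Thus
\begin{equation}\label{eq:chi}
|\chi_j|_\lambda\preceq\lambda^{-2-2\alpha+6\delta}.
\end{equation}

In \eqref{eq:L} the operator $(\partial_j^+)^2$ comes with the coefficient $\sigma(x_i)^2$, which is too rough to be divided out exactly. So let $w$ be the part of the Fourier series of $\sigma^{-2}$ with $|m|\le\lambda$. Since $\sigma^{\pm2}$ satisfy Assumption \ref{asm}(i) and $\tau_0<\alpha$, we have, for these functions of $x_i$,
\begin{equation}\label{eq:w}
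|\sigma|_\lambda+|w|_\lambda\le C,\qquad|w''|_\lambda\preceq\lambda^{2-\alpha},\qquad|\sigma^2w-1|_\lambda\le C|w-\sigma^{-2}|_\lambda\preceq\lambda^{-\alpha}.
\end{equation}
For $i\ne j$ we set
\[
Z^{ij}(x,y)=-w(x_i)\,\chi_j(x,y)\,\partial_i^2K_\lambda(x-y).
\]
By \eqref{eq:chi} and \eqref{eq:w}, $Z^{ij}=\cO(\lambda^{-2s-2\alpha+6\delta})$. Each derivative costs at most a factor $C\lambda^{1+\delta}$, so all second derivatives of $Z^{ij}$ are $\cO(\lambda^{-2\rho+8\delta})$.

\smallskip\noindent
\textbf{Step 3:} Computation of $\cL Z^{ij}$. Four of the six terms in \eqref{eq:L} contain a factor $[\sigma]_1$ or $[\sigma]_2$. By \eqref{eq:sigmanorms} they contribute $\cO(\lambda^{-2\rho-\alpha+8\delta})$. For the other two, note that $\partial_i^+$ annihilates $\chi_j$ and $K_\lambda$, while $\partial_j^+$ annihilates $w(x_i)$ and $K_\lambda$. By \eqref{eq:chi} and \eqref{eq:w},
\begin{align*}
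\sigma(x_j)^2(\partial_i^+)^2Z^{ij}&=-\sigma(x_j)^2w''(x_i)\,\chi_j\,\partial_i^2K_\lambda=\cO(\lambda^{-2\rho-\alpha+6\delta}),\\
\sigma(x_i)^2(\partial_j^+)^2Z^{ij}&=-(\sigma^2w)(x_i)\,\big((\partial_j^+)^2\chi_j\big)\,\partial_i^2K_\lambda
=-\big((\partial_j^+)^2\chi_j\big)\,\partial_i^2K_\lambda+\cO(\lambda^{-2\rho-\alpha+8\delta}).
\end{align*}
By \eqref{eq:poisson}, the leading terms cancel the sum in \eqref{eq:step1}. Since $\alpha-8\delta\ge\delta_1$, the kernel $Z^{12}+Z^{21}$ satisfies \eqref{eq:corr}. So does its symmetric part $Z_\lambda$, because $\cL$ commutes with the exchange of $x$ and $y$, and $g_\lambda$ is even.

Finally, $\|Z_\lambda\|_{L^2\to L^2}\preceq\lambda^{-2s-2\alpha+6\delta}$, and $Z_\lambda$ involves only frequencies below $C\lambda^{1+\delta}$ on both sides. This gives \eqref{eq:Zbound}, since $9\delta<\alpha/2$.
\end{proof}

Given $\lambda_0$, we set
\[
Z=\sum_{\lambda\ge\lambda_0}Z_\lambda,\qquad G=g(D)+Z,\qquad\cN(\theta)=\langle G\theta,\theta\rangle .
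\]
By \eqref{eq:Zbound}, $\|Z\|_{H^{-s}\to H^s}\le C\lambda_0^{-3\alpha/2}$. We fix $\lambda_0$ so large that
\begin{equation}\label{eq:equiv}
C^{-1}\|\theta\|_{-s}^2\le\cN(\theta)\le C\|\theta\|_{-s}^2 .
\end{equation}
Again by \eqref{eq:Zbound}, the following operators are bounded:
\begin{equation}\label{eq:Gmap}
Z:H^{-a}\to H^{a'}\quad(a,a'\ge0,\ a+a'\le2s+\alpha),\qquad G:H^{-a}\to H^{2s-a}\quad(0\le a\le2s).
\end{equation}

\begin{theorem}\label{thm:ito}
There are constants $c,C>0$, depending only on $\sigma$ and $\rho$, with the following property. Let $\theta$ be a solution with source $f$. Suppose that $f$ is a finite sum of adapted terms $f^n$, each satisfying $\int_0^T\|\theta_t\|_{-a_n}\|f^n_t\|_{a_n-2s}\,dt<\infty$ a.s. for some $a_n\in[0,2s]$. Then $\cN(\theta_t)$ is a continuous semimartingale and
\begin{equation}\label{eq:ito}
d\cN(\theta_t)\le\Big(-c\|\theta_t\|_{-\rho}^2+C\cN(\theta_t)+2\langle G\theta_t,f_t\rangle\Big)dt+dM_t
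\end{equation}
for a continuous local martingale $M$.
\end{theorem}

\begin{proof}
Let $G^\Lambda=g^\Lambda(D)+\sum_{\lambda_0\le\lambda\le\Lambda}Z_\lambda$. These operators satisfy the bounds on $G$ in \eqref{eq:Gmap} uniformly, and converge strongly to $G$ between the same spaces. Each of them maps $H^{-3}$ to $H^3$, and has a smooth kernel whose derivatives decay rapidly in $x-y$. For $\theta\in L^2$ we have
\[
2\langle G^\Lambda\theta,L\theta\rangle+\sum_k\langle G^\Lambda V_k\theta,V_k\theta\rangle=\langle(\cL G^\Lambda)\theta,\theta\rangle .
\]
So It\^o's formula in $H^{-3}$ gives, with a continuous local martingale $M^\Lambda$,
\begin{equation}\label{eq:itoL}
\langle G^\Lambda\theta_t,\theta_t\rangle=\langle G^\Lambda\theta_0,\theta_0\rangle+\int_0^t\Big(\langle(\cL G^\Lambda)\theta_r,\theta_r\rangle+2\langle G^\Lambda\theta_r,f_r\rangle\Big)dr+M^\Lambda_t .
\end{equation}

Write $\cL G^\Lambda=(\cA g^\Lambda)(D)+R^\Lambda$, and fix $\tau\in(\rho,\tau_0]$ with $2(\tau-\rho)<\delta_1$. By \eqref{eq:corr} and Lemma \ref{lem:calc}(i), $R^\Lambda$ converges to an operator $R$ in the operator norm from $H^{-\tau}$ to $H^\tau$. Here the finitely many uncorrected terms, with $\lambda<\lambda_0$, are bounded by Lemma \ref{lem:calc}(iii) and (i). By Proposition \ref{prop:g}, the operators $\cL G^\Lambda$ are uniformly bounded on $L^2$ and converge strongly to $Q=(\cA g)(D)+R$. The same proposition, with \eqref{eq:interp} and \eqref{eq:equiv}, gives for some $c>0$
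\[
\langle Q\theta,\theta\rangle\le-2c\|\theta\|_{-\rho}^2+C\|\theta\|_{-\tau}^2\le-c\|\theta\|_{-\rho}^2+C\cN(\theta).
\]

Almost surely, all terms of \eqref{eq:itoL} other than $M_t^\Lambda$ converge for every $t$. Hence $M^\Lambda_t$ converges to some $M_t$. Stop the processes when $\|\theta_t\|_{-s}$, or $\int_0^t\|\theta_r\|_0^2dr$, or one of the integrals in the hypothesis, first exceeds a given large level. The stopped $M^\Lambda$ are then martingales which are bounded uniformly in $\Lambda$. By Doob's inequality, the stopped $M$ is a continuous martingale. This proves \eqref{eq:ito}.
\end{proof}

\section{The It\^o-Tanaka trick for adapted functions and some applications}\label{sec:main}

\subsection{Main result}

\begin{theorem}\label{thm:main}
Let Assumption \ref{asm} hold. Let $\theta_0\in H^{\alpha-1}$, and let $f\in L^2(\Omega\times[0,T];H^{2\alpha-2})$ be adapted. Then \eqref{eq:spde} has a unique solution, and
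\begin{equation}\label{eq:main}
\sup_{t\le T}\E\|\theta_t\|_{\alpha-1}^2+\E\int_0^T\|\theta_t\|_0^2\,dt\le C\Big(\|\theta_0\|_{\alpha-1}^2+\E\int_0^T\|f_t\|_{2\alpha-2}^2\,dt\Big),
\end{equation}
where $C$ depends only on $\sigma$ and $T$.
\end{theorem}

\begin{proof}
Take $\rho=0$, so that $s=1-\alpha$. By \eqref{eq:Gmap}, $2\langle G\theta,f\rangle\le\frac c2\|\theta\|_0^2+C\|f\|_{-2s}^2$. We insert this in \eqref{eq:ito}, multiply by $e^{-Ct}$, localize and use Fatou's lemma. For every solution and every stopping time $\varsigma\le T$ we obtain
\[
\E\,\cN(\theta_\varsigma)+\E\int_0^\varsigma\|\theta_t\|_0^2\,dt\le CB,
\]
where $B$ is the bracket on the right of \eqref{eq:main}. This gives \eqref{eq:main} and, by linearity, uniqueness. Taking for $\varsigma$ a hitting time gives $\PP(\sup_t\cN(\theta_t)\ge\eps)\le CB/\eps$.

For existence, we approximate $\theta_0$ and $f$ by data which are bounded in $L^2$, and use Lemma \ref{lem:exist} with $b=0$. By the above bounds, the solutions converge in $L^2(\Omega\times[0,T];L^2)$, and in probability in $L^\infty(0,T;H^{\alpha-1})$. The limit is a solution.
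\end{proof}

\begin{remark}
If $\sigma$ is replaced by a Lipschitz function, or if one of the two Brownian motions is removed, the solution with $f=0$ is an area-preserving rearrangement of $\theta_0$. Then \eqref{eq:main} fails for rapidly oscillating data. So both shear flows are needed, and the range $\alpha<1$ cannot be enlarged.
\end{remark}

\subsection{Example: Random drifts and conservation laws}

Let $\Psi(\omega,t,x,v)\in\R^2$ be jointly measurable and adapted, with
\[
\Psi(\omega,t,x,0)=0,\qquad|\Psi(\omega,t,x,v)-\Psi(\omega,t,x,v')|\le\bar b_t(\omega,x)\,|v-v'|,
\]
where $\bar b$ is adapted. We consider
\begin{equation}\label{eq:flux}
d\theta+\dv\Psi(\omega,t,x,\theta)\,dt+\sum_kV_k\theta\circ dW^k_t=0,
\end{equation}
that is, \eqref{eq:spde} with source $-\dv\Psi(\theta)$.

\begin{theorem}\label{thm:flux}
Let $p\in(2,\infty]$ and $q\in(2,\infty)$ satisfy
\begin{equation}\label{eq:LPS}
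\frac2p+\frac{2-2\alpha}q\le1-2\alpha,
\end{equation}
and suppose that $\bar b\in L^q(0,T;L^p)$ a.s. Then \eqref{eq:flux} has a unique solution for every $\theta_0\in H^{\alpha-1}$.
\end{theorem}

\begin{proof}
Take $\rho=0$, and set $\ell_t=\|\bar b_t\|_{L^p}$ and $a=2s-1-2/p$. Condition \eqref{eq:LPS} says that $a\ge2s/q$. By \eqref{eq:prod},
\begin{equation}\label{eq:lip}
\|\dv\Psi(v)-\dv\Psi(v')\|_{a-2s}\le C_1\ell\,\|v-v'\|_0 .
\end{equation}
Let $\theta$ be a solution whose source satisfies $\|f\|_{a-2s}\le C_1\ell\phi$, where $\phi\ge0$ is adapted and a.s. square integrable in time. By \eqref{eq:Gmap}, interpolation and Young's inequality,
\[
2|\langle G\theta,f\rangle|\le C\ell\phi\|\theta\|_{-a}\le C\ell\phi\,\|\theta\|_0^{1-2/q}\|\theta\|_{-s}^{2/q}\le\frac c8\phi^2+\frac c2\|\theta\|_0^2+C\ell^q\cN(\theta).
\]
In particular Theorem \ref{thm:ito} applies. With $\mathcal E_t=\exp(-C_2\int_0^t(1+\ell_r^q)dr)$ and $C_2$ large, it gives, for all stopping times $\varsigma\le T$,
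\begin{equation}\label{eq:contr}
\E\big[\mathcal E_\varsigma\cN(\theta_\varsigma)\big]+\frac c2\,\E\int_0^\varsigma\mathcal E_t\|\theta_t\|_0^2\,dt\le\cN(\theta_0)+\frac c8\,\E\int_0^T\mathcal E_t\phi_t^2\,dt .
\end{equation}

If the right-hand side is finite, a solution with source $f$ exists. Indeed, Theorem \ref{thm:main} provides solutions with sources $f\mathbf 1_{\{\ell\phi\le n\}}$. We apply \eqref{eq:contr} to their differences, with $\phi\mathbf 1_{\{\ell\phi>n\}}$ in place of $\phi$. As $\mathcal E_T>0$, they converge in probability in $L^\infty(0,T;H^{\alpha-1})\cap L^2(0,T;L^2)$.

Let $\mathcal H$ be the Hilbert space of adapted $v$ with $\E\int_0^T\mathcal E_t\|v_t\|_0^2dt<\infty$. To $v\in\mathcal H$ we associate the solution with datum $\theta_0$ and source $-\dv\Psi(v)$. By \eqref{eq:lip} and \eqref{eq:contr}, this map is a contraction of $\mathcal H$, and its fixed point solves \eqref{eq:flux}. If $\theta$ is the difference of any two solutions, we may take $\phi=\|\theta\|_0$. Then $\mathcal E\cN(\theta)$ is a nonnegative local supermartingale starting from $0$, so $\theta=0$.
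\end{proof}

\begin{remark}
For $\Psi=b(\omega,t,x)v$, we obtain the continuity equation with an arbitrary adapted drift. If $2/p+2/q<1$, then \eqref{eq:LPS} holds for small $\alpha$. For $\Psi=\Psi(v)$ Lipschitz and $\alpha<1/2$, we obtain a scalar conservation law. Definition \ref{def:sol} contains no entropy condition.
\end{remark}

\subsection{Example: The Euler equations and other active scalars}\label{sec:euler}

Let $\kappa\in[0,1]$ and $\cK=\mathfrak m(D)$, where $\mathfrak m:\R^2\setminus\{0\}\to\mathbb C^2$ is smooth and homogeneous of degree $-\kappa$, with $\xi\cdot\mathfrak m(\xi)=0$ and $\mathfrak m(-\xi)=\overline{\mathfrak m(\xi)}$. We consider
\begin{equation}\label{eq:active}
d\theta+\dv(\theta\,\cK\theta)\,dt+\sum_kV_k\theta\circ dW^k_t=f\,dt .
\end{equation}
The Euler equations correspond to $\cK=\nabla^\perp\Delta^{-1}$ and $\kappa=1$. The SQG equation, $\cK=\nabla^\perp(-\Delta)^{-1/2}$, and the porous media equation, $\cK=\nabla^\perp(-\Delta)^{-1}\partial_1$, have $\kappa=0$. We write $E_p=L^1\cap L^p$.

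\begin{theorem}\label{thm:euler}
Let Assumption \ref{asm} hold, and let $p\in(1,\infty)$ satisfy
\begin{equation}\label{eq:sub}
2\alpha+\frac2p<1+\kappa .
\end{equation}
Let $\theta_0\in E_p$ and let $f\in L^1(0,T;E_p)$ be deterministic. Then \eqref{eq:active} has a solution which is adapted to the augmented filtration of $W$ and belongs to $L^\infty(\Omega\times[0,T];E_p)$. Every solution with the same data and the same $W$, whose paths are a.s. in $L^\infty(0,T;E_p)$, coincides with it.
\end{theorem}

By \eqref{eq:sub} and the Sobolev embedding, $E_p\subset H^{\alpha-1}$. For $p\ge2$ the integrability required in Definition \ref{def:sol} is thus automatic, and uniqueness holds among all adapted weak solutions in $L^\infty(0,T;E_p)$. For $p<2$ the condition $\theta\in L^2(0,T;L^2)$ is part of the uniqueness class. Condition \eqref{eq:sub} says that the nonlinearity is subcritical with respect to a dissipation of order $2-2\alpha$. We do not treat the case of equality.

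\begin{lemma}\label{lem:nonlin}
Assume \eqref{eq:sub}. There are $0\le\rho<\tau<\alpha$, with $\rho=0$ if $\alpha<1/2$, such that for all $v\in E_p$, $u\in H^{\kappa-\rho}$ and $\theta\in L^2$,
\begin{gather}
\|vu\|_{-1}\le\|vu\|_{1+\tau-2s}\le C\|v\|_{E_p}\|u\|_{\kappa-\rho},\label{eq:n1}\\
\|\theta\,\cK v\|_{-1}\le C\|v\|_{E_p}\|\theta\|_{-\rho},\qquad\|\theta\,\cK v\|_{1-2s}\le C\|v\|_{E_p}\|\theta\|_0,\label{eq:n2}\\
|\langle\theta\,\cK v,\nabla G\theta\rangle|\le C\|v\|_{E_p}\|\theta\|_{-\rho}\|\theta\|_{-\tau}.\label{eq:n3}
\end{gather}
\end{lemma}

\begin{proof}
Let $\eta=\kappa-2/p$, so that $2\alpha-1<\eta<1$. If $\alpha\ge1/2$, choose $\rho$ with $2\alpha-1<\rho<\min(\alpha,\eta)$. In both cases $2\alpha-1<\rho\le\kappa$. Put $a=2s-1-\tau$. For $\tau>\rho$ close enough to $\rho$, we have $0<a<1$ and $a+(\kappa-\rho)>2/p$. So \eqref{eq:prod} applies with some $a_1\le a$ and $a_2\le\kappa-\rho$, and gives \eqref{eq:n1}. We now normalize $\|v\|_{E_p}=1$.

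\smallskip\noindent
\textbf{First case:} $\alpha<1/2$. Define $p_1$ by $2/p_1=a+\kappa$. Then $1<p_1<p$, and $\cK$ maps $L^{p_1}$ to $L^{2/a}$ by the Mikhlin and Hardy-Littlewood-Sobolev theorems. By \eqref{eq:prod}, $\|\theta\,\cK v\|_{-a}\le C\|\theta\|_0$. This gives \eqref{eq:n2}. It also gives \eqref{eq:n3}, because $\|\nabla G\theta\|_a\le C\|\theta\|_{-\tau}$ by \eqref{eq:Gmap}.

\smallskip\noindent
\textbf{Second case:} $\alpha\ge1/2$. Let $b=\cK v$. For dyadic $\mu$ we have $\|P_\mu b\|_{L^\infty}\le C\mu^{-\eta}$. This follows from Bernstein's inequality if $\mu\ge2$, and from the local integrability of $\mathfrak m$ and the boundedness of $\hat v$ if $\mu=1$. So $b$ is bounded and $\eta$-H\"older. Since $\rho<\eta$ and $2s\ge1$, this gives \eqref{eq:n2}.

We may assume that $\tau<\eta$ and $2(\tau-\rho)<\min(1-\alpha,\eta+1-2\alpha)$. Then $2\tau+1\le2s+\alpha$, and by \eqref{eq:Gmap}
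\[
|\langle\theta b,\nabla Z\theta\rangle|\le\|\theta b\|_{-\tau}\|Z\theta\|_{1+\tau}\le C\|\theta\|_{-\tau}^2 .
\]
It remains to treat $g(D)=\sum_\lambda K_\lambda*$. Put $b'=P_{\le\lambda}b$ and $\theta'=P_{\le4\lambda}\theta$. Since $\nabla K_\lambda$ is odd,
\[
\langle\theta b',\nabla K_\lambda*\theta\rangle=\frac12\iint\big(b'(x)-b'(y)\big)\cdot\nabla K_\lambda(x-y)\,\theta'(x)\theta'(y)\,dx\,dy .
\]
We have $\|\nabla b'\|_{L^\infty}\le C\lambda^{1-\eta}$ and $\int|z||\nabla K_\lambda(z)|dz\le C\lambda^{-2s}$. So this term is bounded by $C\lambda^{1-\eta-2s+2\tau}\|\theta\|_{-\tau}^2$. For $\mu>\lambda$,
\[
|\langle\theta P_\mu b,\nabla K_\lambda*\theta\rangle|\le C\mu^{-\eta}\|P_{\le4\mu}\theta\|_0\|\nabla K_\lambda*\theta\|_0\le C\mu^{\tau-\eta}\lambda^{1-2s+\tau}\|\theta\|_{-\tau}^2,
\]
and the sum over $\mu>\lambda$ obeys the same bound as the previous term. Finally,
\[
1-\eta-2s+2\tau=2\alpha-1-\eta+2(\tau-\rho)<0,
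\]
so we can sum over $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:euler}]
We take $\rho$ and $\tau$ from Lemma \ref{lem:nonlin}. To control the low frequencies of the velocity, let $\Pi$ be the multiplier with symbol $|\xi|^{-1}\mathbf 1_{|\xi|\le1}$, and set
\[
|\theta|_*^2=\cN(\theta)+\|\Pi\theta\|_0^2,\qquad|\theta|_\circ^2=\|\theta\|_{-\rho}^2+\|\Pi\theta\|_0^2 .
\]
Then $|\theta|_*+\|\cK\theta\|_{\kappa-\rho}\le C|\theta|_\circ$.

\smallskip\noindent
\textbf{Step 1:} A stability inequality. For $i=1,2$, let $\theta^i$ be a solution with source $f^i-\dv(\theta^i\cK v^i)$. We assume that $f^i\in L^1(0,T;E_p)$, and that $\theta^i$ and the adapted process $v^i$ are a.s. bounded in $E_p$. Denote the differences by $\bar\theta=\theta^1-\theta^2$, $\bar v$ and $\bar f$, and suppose that
\[
|\bar\theta_0|_*+\int_0^T\big(|\bar f_t|_*+|\bar v_t|_\circ^2\big)dt<\infty,\qquad\PP\text{-a.s.}
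\]
The source of $\bar\theta$ is $\bar f-\dv J$, where
\[
J=\theta^1\cK v^1-\theta^2\cK v^2=\bar\theta\,\cK v^1+\theta^2\,\cK\bar v .
\]
Let $\ell=1+\|v^1\|_{E_p}+\|\theta^2\|_{E_p}$. By Lemma \ref{lem:nonlin}, Theorem \ref{thm:ito} applies to the three terms of the source, with $a_n=s,0,\tau$ respectively, and
\begin{equation}\label{eq:J}
\|J\|_{-1}\le C\ell\big(|\bar\theta|_\circ+|\bar v|_\circ\big),\qquad|\langle J,\nabla G\bar\theta\rangle|\le C\ell\big(|\bar\theta|_\circ+|\bar v|_\circ\big)\|\bar\theta\|_{-\tau}.
\end{equation}

The operator $\Pi\partial_k$ maps every $H^a$ to $L^2$. Apart from $\bar f$, every term in the equation for $\bar\theta$ is a divergence, and $\theta^i\cK v^i\in L^2(0,T;H^{-1})$ by \eqref{eq:n2}. Hence $\Pi\bar\theta$ is an It\^o process in $L^2$. This fact does not use the assumption on $\bar v$. Since $\sigma$ is a multiplier of $H^{-\tau}$, we have $\|\Pi V_k\bar\theta\|_0+\|\Pi L\bar\theta\|_0\le C\|\bar\theta\|_{-\tau}$. Therefore
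\[
d\|\Pi\bar\theta\|_0^2\le C\Big(\|\Pi\bar\theta\|_0\big(\|J\|_{-1}+\|\bar\theta\|_{-\tau}+\|\Pi\bar f\|_0\big)+\|\bar\theta\|_{-\tau}^2\Big)dt+dM,
\]
where $M$ denotes a local martingale which may change from line to line. We add this to \eqref{eq:ito} and use \eqref{eq:J}:
\[
d|\bar\theta|_*^2\le\Big(-c|\bar\theta|_\circ^2+C\ell\big(|\bar\theta|_\circ+|\bar v|_\circ\big)\big(\|\bar\theta\|_{-\tau}+|\bar\theta|_*\big)+C|\bar\theta|_*|\bar f|_*\Big)dt+dM .
\]
By Young's inequality and \eqref{eq:interp}, there is a nondecreasing function $k$ such that
\begin{equation}\label{eq:stab}
d|\bar\theta|_*^2\le\Big(-\frac c2|\bar\theta|_\circ^2+\frac c8|\bar v|_\circ^2+k(\ell)|\bar\theta|_*^2+C|\bar\theta|_*|\bar f|_*\Big)dt+dM .
\end{equation}

\smallskip\noindent
\textbf{Step 2:} Uniqueness. Let $\theta^1,\theta^2$ solve \eqref{eq:active} with the same data, and take $v^i=\theta^i$. Since $\Pi\bar\theta$ is continuous in $L^2$, the assumption on $\bar v$ holds. By \eqref{eq:stab}, the process $\exp(-\int_0^tk(\ell_r)dr)\,|\bar\theta_t|_*^2$ is a nonnegative local supermartingale starting from $0$. Hence $\theta^1=\theta^2$.

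\smallskip\noindent
\textbf{Step 3:} Existence for $p\ge2$. We work in the augmented filtration of $W$. The operator $\cK$ maps $E_p$ to $L^q$ for some $q\in[2,\infty)$. So Lemma \ref{lem:exist} gives a solution $\theta^{(0)}$ with drift $b=0$ and, inductively, a solution $\theta^{(n+1)}$ with drift $b=\cK\theta^{(n)}$, all with the data $\theta_0,f$. They satisfy \eqref{eq:Lp}, so $\ell$ is bounded by a constant when Step 1 is applied to two consecutive iterates. For a large constant $k_0$, set
\[
d_n=\E\int_0^Te^{-k_0t}\,\big|\theta^{(n+1)}_t-\theta^{(n)}_t\big|_\circ^2\,dt .
\]
We have $d_0<\infty$, because the It\^o process $\Pi(\theta^{(1)}-\theta^{(0)})$ starts from $0$ and has bounded coefficients. By \eqref{eq:stab}, $d_{n+1}\le d_n/4$. Thus there is an adapted $\theta$ such that $\E\int_0^T|\theta^{(n)}-\theta|_\circ^2\,dt\to0$, and it satisfies \eqref{eq:Lp}. By the first bound in \eqref{eq:J}, $\theta^{(n+1)}\cK\theta^{(n)}$ converges to $\theta\,\cK\theta$ in $L^2(\Omega\times[0,T];H^{-1})$. The linear terms converge because $\sigma$ is a multiplier of $H^{-\rho}$. So a version of $\theta$ solves \eqref{eq:active}.

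\smallskip\noindent
\textbf{Step 4:} Existence for $p<2$. Here $\alpha<1/2$ and $\rho=0$, and \eqref{eq:sub} also holds with $2$ in place of $p$. Step 3 gives solutions $\theta^\lambda$ for the data $P_{\le\lambda}\theta_0$ and $P_{\le\lambda}f$. By \eqref{eq:Lp} they are bounded in $E_p$, uniformly in $\lambda$. We apply \eqref{eq:stab} to two of them, with $v^i=\theta^i$. For any $A>\int_0^T|\bar f|_*dt$ we have $2|\bar\theta|_*|\bar f|_*\le|\bar f|_*(A+|\bar\theta|_*^2/A)$. An integrating factor then yields
\[
\E\int_0^T|\bar\theta_t|_\circ^2\,dt\le C\Big(|\bar\theta_0|_*+\int_0^T|\bar f_t|_*\,dt\Big)^2 .
\]
The operator $\Pi$ annihilates $\bar\theta_0$ and $\bar f$, and $E_p\subset H^{\alpha-1}$. So the right-hand side tends to $0$ as both indices tend to infinity. The sequence $\theta^\lambda$ therefore converges, in particular in $L^2(\Omega\times[0,T];L^2)$, and we conclude as in Step 3.
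\end{proof}

\subsection{Example: The equation of characteristics}

In \cite{FGP10} the noise restores uniqueness by producing a flow of characteristics. The mechanism here is different, since Theorem \ref{thm:main} rules out such a flow even when there is no drift.

\begin{cor}\label{cor:sde}
Under Assumption \ref{asm}, the set of $x\in\R^2$ for which pathwise uniqueness fails for
\[
dX^1_t=\sigma(X^2_t)\,dW^1_t,\qquad dX^2_t=\sigma(X^1_t)\,dW^2_t,\qquad X_0=x,
\]
is not Lebesgue negligible.
\end{cor}

\begin{proof}
Suppose that pathwise uniqueness holds for almost every $x$, and let $X^\eps$ be the flow of \eqref{eq:flow} with $b=0$. We use a theorem of Kaneko and Nakao \cite{KN}: if bounded continuous coefficients converge uniformly and the limit equation is pathwise unique, then the solutions converge in $L^2(\Omega)$. So $X^\eps_t(x)$ converges in $L^2(\Omega)$ for almost every $x$. The inverse $(X^\eps_t)^{-1}$ is the value at time $t$ of the same flow driven by the Brownian motion $r\mapsto W_{t-r}-W_t$. Hence $(X^\eps_t)^{-1}(x)$ converges as well.

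Let $\theta_0\in C_c^\infty$ and $\theta^\eps_t=\theta_0\circ(X^\eps_t)^{-1}$. As $\sigma$ is bounded, $\E|\theta^\eps_t(x)|^2\le Ce^{-|x|^2/C}$, uniformly in $\eps$ and $t\le T$. By dominated convergence, $\theta^\eps$ converges strongly in $L^2(\Omega\times[0,T]\times\R^2)$. By the proof of Lemma \ref{lem:exist}, the limit $\theta$ solves \eqref{eq:spde} with $f=0$. Then \eqref{eq:main} gives
\[
T\|\theta_0\|_0^2=\E\int_0^T\|\theta_t\|_0^2\,dt\le C\|\theta_0\|_{\alpha-1}^2\qquad\text{for all }\theta_0\in C_c^\infty,
\]
which is false.
\end{proof}

\begin{remark}
In dimension one, pathwise uniqueness holds for $\frac12$-H\"older diffusion coefficients by the Yamada-Watanabe theorem, and Barlow \cite{Barlow} gave nondegenerate counterexamples below this exponent. Corollary \ref{cor:sde} shows that in the plane no H\"older exponent below $1$ is sufficient, even for autonomous diagonal coefficients close to the identity. Counterexamples with additive noise and drifts of negative regularity are given in \cite{HR}.
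\end{remark}

\end{document}
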